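# The sharp logarithm in Gromov's systolic bound for simplicial height

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1983 Gromov bounded the simplicial height of an $n$-dimensional homology class of systolic volume $V$ by $CV\exp(C\sqrt{\log V})$. We prove the bound $C_nV\log^n(2+V)$, which is sharp in every dimension. The same bound holds for the Betti numbers and the logarithm of the homological torsion of oriented aspherical manifolds. In dimension two we show that the number of groups without free factor $\mathbb Z$ and of systolic area at most $T$ is $\exp\Theta(T\log^3T)$. We also show that the systolic area of $\mathbb Z^d$ is $\Theta(d^2/\log^2d)$, and that systolic area is sublinear on free powers.

## 1. Introduction

A *Riemannian polyhedron* is a finite simplicial complex with a smooth Riemannian metric on each closed simplex, the metrics agreeing on faces. We write
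$$\Phi_n(V)=V\log^n(2+V).$$
The letters $c,C$ denote positive absolute constants, and $c_n,C_n$ denote positive constants depending only on $n$. The symbol $\asymp$ means equality up to constant factors.

### Simplicial height

Let $\pi$ be a group and let $0\ne\xi\in H_n(\pi;\mathbb Z)$, with $n\ge2$. A *geometric cycle* representing $\xi$ is a closed oriented $n$-pseudomanifold $X$ with a map $f:X\to K(\pi,1)$ such that $f_*[X]=\xi$. Given a metric on $X$, let $\operatorname{sys}_f$ be the least length of a loop whose image under $f$ is non-contractible.

The *systolic volume* $\mathfrak S(\xi)$ is the infimum of $\operatorname{vol}(X)/\operatorname{sys}_f^n$ over all such cycles and metrics. The *simplicial height* $h(\xi)$ is the least total number of simplices in a geometric cycle representing $\xi$.

Gromov [G83, 6.4.C″ and 6.4.D′], [G96, 3.C.3] proved
$$\mathfrak S(\xi)\ge c_n\frac{h(\xi)}{\exp\big(C_n\sqrt{\log h(\xi)}\big)},\qquad \mathfrak S(\xi)\ge c_n\frac{\|\xi\|}{\log^n(2+\|\xi\|)};$$
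see also [Bu]. Here $\|\xi\|$ is the real simplicial norm. It vanishes for torsion classes and for amenable groups, where the height can be arbitrarily large. To my knowledge the first bound has not been improved, and the factor $\exp(C\sqrt{\log})$ persists in later work [BBB], [Ch]. We determine the correct factor.

**Theorem A.** For every $\pi$ and every nonzero $\xi\in H_n(\pi;\mathbb Z)$, we have $h(\xi)\le C_n\Phi_n(\mathfrak S(\xi))$. Hence
$$\mathfrak S(\xi)\ge c_n\frac{h(\xi)}{\log^n h(\xi)}.$$
For every $n\ge2$, this is attained up to a constant factor by classes of arbitrarily large height.

**Theorem B.** Let $M$ be a closed connected oriented Riemannian $n$-manifold. Put $V=\operatorname{vol}(M)/\operatorname{inj}(M)^n$, where inj is the injectivity radius. If $M$ is aspherical, one may instead put $V=\operatorname{vol}(M)/\operatorname{sys}(M)^n$. Then, for every $k$ and every field $\mathbb F$,
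$$b_k(M;\mathbb F)+\log|\operatorname{Tors}H_k(M;\mathbb Z)|\le C_n\Phi_n(V).$$

### Systolic area of groups

For a finitely presentable group $G$, the *systolic area* $\sigma(G)$ is the infimum of $\operatorname{area}/\operatorname{sys}^2$ over Riemannian 2-polyhedra with fundamental group $G$. The *simplicial complexity* $\kappa(G)$ is the least number of triangles in a simplicial 2-complex with fundamental group $G$.

Let $\mathcal G(T)$ be the set of isomorphism classes of groups that have no free factor $\mathbb Z$ and satisfy $\sigma\le T$. Gromov [G96, p. 337] asked how many groups have bounded systolic area. The best previous results I know are due to Rudyak–Sabourau [RS] and Babenko–Balacheff–Bulteau [BBB]:
$$c\,\kappa\, e^{-C\sqrt{\log\kappa}}\le\sigma\le\frac{\kappa}{2\pi}\quad\text{for nontrivial groups without free factor }\mathbb Z,$$
$$c\,d^2e^{-C\sqrt{\log d}}\le\sigma(\mathbb Z^d)\le Cd^2,\qquad cT\le\log|\mathcal G(T)|\le CTe^{C\sqrt{\log T}}.$$
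We improve all six inequalities.

**Theorem C.** Every non-free finitely presentable group satisfies
$$c\,\frac{\kappa(G)}{\log^2\kappa(G)}\le\sigma(G)\le C\,\frac{\kappa(G)}{\log\kappa(G)}.$$

**Theorem D.** For $d\ge2$, we have $\sigma(\mathbb Z^d)\asymp d^2/\log^2d$.

**Theorem E.** As $T\to\infty$, we have $\log|\mathcal G(T)|\asymp T\log^3T$.

Theorem E solves Gromov's counting problem up to the constant in the exponent.

In [BBB, §2.4] it is shown that $\kappa(G^{*k})$ grows linearly in $k$ for non-free $G$, and the analogous question for $\sigma$ is described as "completely open". Theorem C answers it negatively for every such $G$, since it gives $\sigma(G^{*k})=O_G(k/\log k)$.

The lower bound in Theorem C is sharp by Theorem D. I do not know whether the upper bound is sharp.

### Method

Borghini and Minian [BM] computed $\kappa$ for surface groups. They simplify an arbitrary complex while retaining its map to an Eilenberg–MacLane space, and discard the lower-dimensional part that is left over. Non-degeneracy of the cup product shows that the discarded part carries none of the relevant cohomology, so only top-dimensional cells need to be counted.

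We also simplify a complex, but metrically. We use Papasoglu's minimal separating sets [P], [N], and Alpert's colouring of the resulting filtration [A]. The new step is to compare a minimal separator with a competitor modified in many balls at once. The balls are taken in random order, as in the partitions of Călinescu, Karloff and Rabani [CKR]. Each dimension then costs one logarithm.

## 2. Cutting along many balls at once

Let $X$ be a connected Riemannian polyhedron of dimension $n$. The words *subpolyhedron* and *PL* refer to the linear structure of its simplices. The volume $\operatorname{vol}_0$ counts points, and a set of negative dimension is empty. We write $B(P,r)$ for the closed $r$-neighbourhood of $P$ in $X$, and we put $\mathsf H_N=1+\frac12+\dots+\frac1N$.

Fix $k\ge1$, a radius $r_0>0$, and subpolyhedra $\Sigma\subset Z\subset X$ with $\dim Z\le k$ and $\dim\Sigma\le k-1$. A *cut* of $(Z,\Sigma)$ is a subpolyhedron $S\subset Z$ such that:

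- $\dim S\le k-1$ and $\dim(S\cap\Sigma)\le k-2$;
- every component of $Z\setminus S$ lies in a ball of $X$ of radius $r_0$.

A cut is *$\varepsilon$-minimal* if its $(k-1)$-volume is within $\varepsilon$ of the infimum over all cuts.

**Lemma 1.** Cuts exist. If $S$ is an $\varepsilon$-minimal cut, $P\subset X$ has $N\ge1$ points, and $0\le r<r'\le r_0$, then
$$\operatorname{vol}_{k-1}\big(S\cap B(P,r)\big)\le\frac{\mathsf H_N}{r'-r}\operatorname{vol}_k\big(Z\cap B(P,r')\big)+\varepsilon .$$

*Proof.* Fix $0<\eta<(r'-r)/2$. For each $p\in P$ there is a PL function $f_p$ on $Z$ with
$$|f_p-\operatorname{dist}(p,\cdot)|\le\eta,\qquad \int_Z(|\nabla f_p|-1)_+\,d\operatorname{vol}_k\le\eta. \tag{1}$$
To see this, triangulate $Z$ and interpolate the distance function linearly on finer and finer edgewise subdivisions. The simplices of these subdivisions have only finitely many shapes. The interpolants therefore converge uniformly and have uniformly bounded gradients. By Rademacher's theorem, the gradients converge almost everywhere to the gradient of the distance function, which has norm at most 1. Dominated convergence gives (1).

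Order $P$ as $p_1,\dots,p_N$ and write $f_i=f_{p_i}$. For $t\in I=(r+\eta,r'-\eta)$ put
$$S_t=\bigcup_i\{f_i=t,\ f_j\ge t\text{ for all }j<i\}.$$
This is a subpolyhedron, and it satisfies both dimension conditions for all but finitely many $t$. Its complement in $Z$ is the disjoint union of the open sets
$$O_i=\{f_i<t,\ f_j>t\text{ for all }j<i\}\subset B(p_i,r'),\qquad O_\infty=\{\min_jf_j>t\}.$$
If we choose $r>0$ and $P$ so that $Z\subset B(P,r)$, then $O_\infty$ is empty and $S_t$ is a cut for generic $t$. Thus cuts exist.

In general, the set $S_t\cup(S\cap\{\min_jf_j\ge t\})$ is a cut for generic $t$. Indeed, each component of its complement lies in some $O_i$ with $i\le N$, or in a component of $Z\setminus S$. The set $\{\min_j f_j\ge t\}$ misses $B(P,r)$, so minimality gives
$$\operatorname{vol}_{k-1}(S\cap B(P,r))\le\operatorname{vol}_{k-1}(S_t)+\varepsilon. \tag{2}$$

Let $A_i=\{f_i<f_j\text{ for all }j<i\}$. By considering the least index at which the value $t$ occurs, we see that $S_t=\bigcup_i(A_i\cap\{f_i=t\})$. The coarea formula and (1) give
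$$\int_I\operatorname{vol}_{k-1}(S_t)\,dt\le\sum_i\int_{A_i\cap f_i^{-1}(I)}|\nabla f_i|\le\sum_i\operatorname{vol}_k\big(A_i\cap B(P,r')\big)+N\eta .$$

Now choose the order of $P$ uniformly at random. A fixed point $x$ belongs to $A_i$ only if $f_i(x)$ is the unique minimum of $f_1(x),\dots,f_i(x)$. This has probability at most $1/i$. So for some order the last sum is at most $\mathsf H_N\operatorname{vol}_k(Z\cap B(P,r'))$. For that order, average (2) over $t\in I$. Letting $\eta\to0$ proves the lemma. ∎

## 3. Compressing a polyhedron

**Proposition 2.** Let $X$ be a connected Riemannian $n$-polyhedron and let $R>0$. There are a subdivision $X'$ of $X$, a simplicial complex $K$, and a surjective simplicial map $q:X'\to K$ such that:

(a) the preimage of each vertex is connected;

(b) each edge of $X'$ has length at most $R$, and the preimage of each closed simplex of $K$ has diameter at most $R$ in $X$;

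(c) the number of $n$-simplices of $X'$ on which $q$ is injective is at most $C_n\Phi_n(\operatorname{vol}(X)/R^n)$.

*Proof.* Rescale so that $R=12n+3$. Put $v=\operatorname{vol}(X)$, $r_0=3n$ and $\varepsilon=1/(2n)$.

*Step 1: the filtration.* Let $Z_n=X$, and let $\Sigma_n$ be its $(n-1)$-skeleton. Given $(Z_k,\Sigma_k)$, let $Z_{k-1}$ be an $\varepsilon$-minimal cut. Let $\Sigma_{k-1}$ be the union of $Z_{k-1}\cap\Sigma_k$ and the $(k-2)$-skeleton of a triangulation of $Z_{k-1}$. The process ends with a finite set $Z_0$ and with $\Sigma_0=\emptyset$.

A point of $Z_0\cap\Sigma_k$ would belong to $\Sigma_{k-1},\dots,\Sigma_0$, so there is no such point. Hence
$$Z_k\text{ is a }k\text{-manifold near each point of }Z_0. \tag{3}$$

*Step 2: the size of $Z_0$.* Apply Lemma 1 at each of the $n$ levels, increasing the radius by 1 each time. For nonempty finite $P$ and $0\le r\le2n$, we obtain
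$$|Z_0\cap B(P,r)|\le\mathsf H_{|P|}^{\,n}\Big(\operatorname{vol}B(P,r+n)+\tfrac12\Big). \tag{4}$$

Suppose $Z_0\neq\emptyset$. Taking $P=\{z\}$ and $r=0$ shows that $\operatorname{vol}B(z,n)\ge\frac12$ for every $z\in Z_0$. In particular $v\ge\frac12$.

Next let $P$ be a maximal subset of $Z_0$ with pairwise distances greater than $2n$. The balls $B(p,n)$, $p\in P$, are disjoint, so $|P|\le2v$. Also $Z_0\subset B(P,2n)$. A second use of (4) gives
$$|Z_0|\le2v\,(1+\log 2v)^n. \tag{5}$$

*Step 3: the map.* This step adapts the colouring in [A]. Put $Z_{-1}=\emptyset$, and call the components of $Z_k\setminus Z_{k-1}$ the *strata of level $k$*. Each stratum has diameter at most $6n$.

Choose a subdivision $\mathcal T$ of $X$ in which every $Z_k$ is a subcomplex and every straight segment in a simplex has length at most 1. Each stratum is then a union of open simplices of $\mathcal T$. Let $X'$ be the barycentric subdivision of $\mathcal T$. Let $q$ send each vertex of $X'$ to the stratum containing it. Let $K$ be the complex whose vertices are the strata and whose simplices are the images of simplices of $X'$.

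A stratum is connected, so any two of its open simplices are joined within it by a chain of face relations. This proves (a).

Let $\tau$ be a simplex of $K$. Every point of $q^{-1}(\tau)$ is within distance 1 of a stratum that is a vertex of $\tau$. All these strata meet a common simplex of $X'$. So $q^{-1}(\tau)$ has diameter at most $1+6n+1+6n+1=R$. This proves (b).

An $n$-simplex of $X'$ is a flag $\tau_0\subset\dots\subset\tau_n$ in $\mathcal T$ with $\dim\tau_k=k$. The levels of the interiors of the $\tau_k$ are non-decreasing, and two interiors of equal level lie in the same stratum. So if $q$ is injective on this simplex, then $\tau_k\subset Z_k$ for every $k$.

There are $|Z_0|$ choices for $\tau_0$. By (3), there are two choices for $\tau_k$ once $\tau_{k-1}$ is chosen. Thus there are at most $2^n|Z_0|$ such flags, and (5) gives (c). ∎

**Lemma 3.** Let $q$ be as in Proposition 2.

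(i) The map $q$ is surjective on fundamental groups.

(ii) If $f:X\to K(\pi,1)$ satisfies $\operatorname{sys}_f>4R$, then $f\simeq g\circ q$ for some $g:K\to K(\pi,1)$.

(iii) If $X$ is a smoothly triangulated closed Riemannian manifold with $\operatorname{inj}(X)>(2n+1)R$, then $s\circ q\simeq\mathrm{id}_X$ for some $s:K\to X$.

*Proof.* Part (i) holds because every edge of $K$ lifts and the preimages of vertices are connected. For the other parts, choose a point $x_u\in q^{-1}(u)$ for each vertex $u$ of $K$.

(ii) Map each edge $uu'$ of $K$ to a shortest path from $x_u$ to $x_{u'}$, and compose with $f$. The boundary of a triangle gives a loop in $X$ of length at most $3R$, so the map extends over the 2-skeleton. By asphericity it extends to a map $g$ on $K$.

Join each vertex $y$ of $X'$ to $x_{q(y)}$ by a shortest path. This defines a homotopy from $f$ to $gq$ on the vertices. It extends over the edges, because the relevant loops in $X$ have length at most $4R$. It extends over higher simplices by asphericity.

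(iii) Put $s(u)=x_u$. We extend $s$ inductively so that $s(\tau)\subset B(x_u,2kR)$ for every $k$-simplex $\tau$ and each of its vertices $u$. Fix a vertex $u_0$ of $\tau$. By induction and (b), $s(\partial\tau)$ lies in the ball $B(x_{u_0},(2k-1)R)$, which is contractible. Extend $s$ over $\tau$ inside this ball. By (b), this completes the induction.

Finally, $\operatorname{dist}(x,sq(x))\le(2n+1)R$ for every $x$. The unique shortest geodesics give the homotopy. ∎

## 4. Theorems A and B, and the lower bound in Theorem C

**Proof of Theorem A.** Let $(X,f)$ be a geometric cycle for $\xi$, with any metric, and put $V=\operatorname{vol}(X)/\operatorname{sys}_f^n$. Apply Proposition 2 and Lemma 3(ii) with $R=\operatorname{sys}_f/5$. Let $z$ be the image under $q$ of the fundamental cycle of $X'$. It is an integral simplicial cycle in $K$ of $\ell^1$-norm $m\le C_n\Phi_n(V)$, and $g_*[z]=\xi$.

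Write $z$ as a sum of $m$ oriented simplices. Take disjoint copies of them, and glue their facets in pairs that cancel in $\partial z=0$. After barycentric subdivision, the result is a disjoint union of at most $m$ closed oriented pseudomanifolds. It has at most $C_nm$ simplices, and its natural map to $K$ represents $[z]$.

Join the components by connected sums, using a bounded number of further simplices for each. Composing with $g$ gives a geometric cycle for $\xi$. Thus $h(\xi)\le C_n\Phi_n(V)$, and we take the infimum over $V$.

The second form of the inequality is immediate if $\mathfrak S\ge h$. Otherwise it follows from $\log(2+\mathfrak S)\le\log(2+h)$.

For sharpness, recall that in each dimension $n\ge2$, congruence covers give closed oriented hyperbolic manifolds $M$ of arbitrarily large volume with $\operatorname{sys}M\ge c_n\log\operatorname{vol}M$ [BS], [G96, §3.C], [Mu]. Their fundamental classes satisfy
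$$\mathfrak S\le C_n\frac{\operatorname{vol}M}{\log^n\operatorname{vol}M},\qquad h\ge\|M\|\ge c_n\operatorname{vol}M,$$
the last inequality being the Gromov–Thurston theorem [G82]. ∎

**Proof of Theorem B.** Apply Proposition 2 with $R=\operatorname{inj}(M)/(2n+2)$, or with $R=\operatorname{sys}(M)/5$ in the aspherical case. Lemma 3 gives $s:K\to M$ with $sq\simeq\mathrm{id}$.

Define $z$ as above, and let $K_0$ be the subcomplex generated by its support. It has at most $C_n\Phi_n(V)$ simplices. Duality shows that the rest of $K$ can be discarded (compare [BM]). Restrict $s$ to $K_0$. With coefficients in $\mathbb Z$ or $\mathbb F$, we have
$$s_*(s^*\beta\frown[z])=\beta\frown[M]\qquad\text{for all }\beta\in H^{n-k}(M).$$
By Poincaré duality, $H_k(M)$ is therefore a direct summand of $H_k(K_0)$. This bounds the Betti numbers.

The order of $\operatorname{Tors}H_k(K_0;\mathbb Z)$ divides every nonzero minor of maximal size of the boundary matrix $\partial_{k+1}$. The columns of this matrix have norm at most $\sqrt{n+1}$, so Hadamard's inequality bounds the torsion. ∎

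In even dimensions, the hyperbolic examples above and the Gauss–Bonnet formula show that the bound on the total Betti number is also sharp.

**Proof of the lower bound in Theorem C.** Let $X$ be a Riemannian 2-polyhedron with $\pi_1X=G$. Apply Proposition 2 with $R=\operatorname{sys}(X)/5$. By Lemma 3(i), and Lemma 3(ii) for the classifying map, $q$ induces an isomorphism of fundamental groups. Every triangle of $K$ is the image of a triangle on which $q$ is injective. Hence
$$\kappa(G)\le C\,\sigma(G)\log^2(2+\sigma(G)). \tag{6}$$
We invert this inequality as in the proof of Theorem A. ∎

## 5. Upper bounds for systolic area

The spaces below are glued from polygons and segments along isometries of edges. They become Riemannian polyhedra after subdivision.

**Lemma 4.** Let $Y$ be a Riemannian polyhedron of dimension at most 2 in which every loop of length less than 1 is contractible. Let $\Gamma$ be a finite metric graph, and let $f:\Gamma\to Y$ map edges isometrically onto edges. Neither space need be connected. Then the mapping cone of $f$ has a metric of area at most $\operatorname{area}Y+2\operatorname{length}\Gamma$ in which every loop of length less than 1 is contractible.

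*Proof.* Attach the metric product $\Gamma\times[0,1]$ to $Y$ along $\Gamma\times\{0\}$. Subdivide $\Gamma\times\{1\}$ into edges of length at most 1, and cone it off using isosceles triangles with legs of length 1. The area bound is clear.

A loop that misses $Y$ lies in an open cone, so it is contractible. A loop of length less than 1 that meets $Y$ stays in $Y\cup(\Gamma\times[0,\frac12])$. It can be pushed into $Y$ without increasing its length. ∎

**Proof of Theorem D.** We have $\kappa(\mathbb Z^d)\ge b_2(\mathbb Z^d)=\binom d2$, so (6) gives the lower bound.

For the upper bound we may assume that $d$ is large. Put $m=\lceil d^{1/3}\rceil$ and $k=\lceil d/m\rceil$. By [ES], there is a cubic graph with $2m$ vertices and girth at least $c\log m$. Wedge its components together, rescale, and pass to subgraphs. This gives connected pointed metric graphs $\Gamma_1,\dots,\Gamma_k$ of girth at least 1 and length at most $Cm/\log m$, whose first Betti numbers are at most $m$ and sum to $d$.

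Let
$$Y=\bigcup_{i<j}\Gamma_i\times\Gamma_j\subset\prod_i\Gamma_i,$$
where the remaining coordinates are at the base points. By van Kampen's theorem, $\pi_1Y=\prod_i\pi_1\Gamma_i$. The projections to the factors do not increase length, so $\operatorname{sys}Y\ge1$. Also
$$\operatorname{area}Y\le C(km/\log m)^2\le Cd^2/\log^2d.$$

Each $\pi_1\Gamma_i$ has a basis of edge loops of length $O(m)$. Using Lemma 4, cone off the commutators of the basis elements in each factor, one at a time. The fundamental group becomes $\mathbb Z^d$, and the added area is $O(km^3)=O(d^{5/3})$. ∎

**Proof of the upper bound in Theorem C.** The use of graphs of large girth here is inspired by [BB, Theorem III]. Put $\kappa=\kappa(G)$.

*Step 1: a sparse presentation.* Collapsing a spanning tree in a minimal complex gives a presentation of $G$ with at most $\kappa$ relators, each of length 1, 2 or 3. Generators that occur in no relator can be restored at the end by wedging on long circles, so we ignore them.

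Replace the $j$ occurrences of each generator by new letters $x_1,\dots,x_j$, and add the relators $x_ix_{i+1}^{-1}$ for $i<j$. Now each generator occurs at most three times, and the total length of the relators is at most $9\kappa$.

The barycentric subdivision exhibits the presentation complex as the mapping cone of a graph map $f:\Lambda\to\Theta$. Here $\Lambda$ is the subdivided link of the unique original vertex. The graph $\Theta$ joins midpoints of edges, which we give colour 0, to centres of faces, which we give colour 1.

The degrees in $\Theta$ are at most 3, and each edge of $\Theta$ has two preimages. So the edge set $E$ of $\Lambda$ has size at most $18\kappa$. For $e\in E$, let $f_i(e)$ be the endpoint of $f(e)$ of colour $i$. Each map $f_i$ is at most six-to-one.

*Step 2: a forest.* Put $\ell=\lceil\frac12\log_{12}\kappa\rceil$. Consider graphs $\mathcal F$ with vertex set $E$ that are disjoint unions of paths, allowing paths with one vertex. Let $\mathcal F_i$ be the multigraph on the colour-$i$ vertices of $\Theta$ with one edge $f_i(e)f_i(e')$ for each edge $ee'$ of $\mathcal F$. Its degrees are at most 12.

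Choose $\mathcal F$ maximal subject to the condition that neither $\mathcal F_0$ nor $\mathcal F_1$ has a cycle with at most $\ell$ edges. Then $\mathcal F$ has at most $2\cdot12^\ell$ components.

Indeed, let $e$ be an end of one of the paths. At most $2\cdot6\sum_{j<\ell}12^j\le2\cdot12^\ell$ elements $e'\in E$ have $f_i(e')$ at distance less than $\ell$ from $f_i(e)$ in $\mathcal F_i$ for some $i$. If a path contained no such element, we could join one of its ends to $e$, contradicting maximality.

*Step 3: the complex.* Give the edges of $\Lambda$ and $\Theta$ length 1, and the edges of $\mathcal F$ length $1/\ell$. Form $\Lambda^+$ by attaching $\mathcal F\times[0,1]$ to $\Lambda$, identifying $\{e\}\times[0,1]$ with the edge $e$, directed from colour 0 to colour 1. Form $\Theta^+$ in the same way, using $f(e)$ in place of $e$. Then $f$ extends to a map $f^+:\Lambda^+\to\Theta^+$.

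The mapping cone of $f^+$ is obtained from $\Theta$ by attaching $\operatorname{Cone}(\Lambda^+)$ along $\Lambda$. The contractible complex $\operatorname{Cone}(\Lambda^+)$ deformation retracts onto its contractible subcomplex $\operatorname{Cone}(\Lambda)$. So this mapping cone is homotopy equivalent to the presentation complex.

Collapse the rectangles of $\Lambda^+$ one after another along each path of $\mathcal F$. This retracts $\Lambda^+$ onto a graph $\Lambda'$, consisting of the levels 0 and 1 together with one edge of $\Lambda$ for each path. So the mapping cone of $f^+|_{\Lambda'}$ also has fundamental group $G$. Moreover,
$$\operatorname{area}\Theta^+\le |E|/\ell,\qquad\operatorname{length}\Lambda'\le2|E|/\ell+2\cdot12^\ell .$$

The height function $\Theta^+\to[0,1]$ is 1-Lipschitz, and its levels 0 and 1 are $\mathcal F_0$ and $\mathcal F_1$. A loop of length less than 1 misses one of these two levels. It can be slid vertically into the other without increasing its length, and there it is contractible by the girth condition. Lemma 4 now gives
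$$\sigma(G)\le5|E|/\ell+4\cdot12^\ell\le C\kappa/\log\kappa.\qquad∎$$

## 6. Counting groups: proof of Theorem E

By [BBB, Theorem 1.3], for $N\geq2$ at most $2^{6N\log_2N}$ groups without free factor $\mathbb Z$ satisfy $\kappa\le N$. Together with (6), this gives $\log|\mathcal G(T)|\le CT\log^3T$.

For the lower bound, we construct many covers of a fixed space and distinguish the resulting groups by rigidity, as in [BGLM]. The rigidity we use is an elementary case of the rigidity of line patterns [CM], and we prove it directly.

### 6.1. The groups

Let $F=\langle a,b\rangle$ be the free group of rank two, let $\mathbb T$ be its Cayley tree, and put $\mathcal W=\{a,b,ab,ab^{-1}\}$. A *line* is an unoriented bi-infinite geodesic of $\mathbb T$ that reads $\cdots www\cdots$ for some $w\in\mathcal W$. By inspection, each of the six pairs of edges at a vertex lies on exactly one line.

A transitive pair of permutations of $\{1,\dots,N\}$ defines a connected $N$-sheeted cover $\Gamma=J\backslash\mathbb T$ of the two-petal rose, where $J\le F$ has index $N$. For each $J$-orbit $o$ of lines, let $w_o$ generate the stabilizer in $J$ of one line of $o$. Define
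$$G_\Gamma=\big\langle J,\ (t_o)_o\ \big|\ t_o^2,\ [t_o,w_o]\big\rangle=W\rtimes J.$$
Here $W$ is the free product of groups $\langle t_\lambda\rangle\cong\mathbb Z/2$, one for each line $\lambda$, and $J$ permutes the factors.

**Lemma 5.** The group $G_\Gamma$ has no free factor $\mathbb Z$. If $G_\Gamma\cong G_{\Gamma'}$, then $\Gamma\cong\Gamma'$ as unlabelled graphs.

*Proof.* For a nonempty proper clopen set $U\subset\partial\mathbb T$, let $\nu(U)$ be the number of lines with exactly one end in $U$. Call $U$ a *half* if it is the set of ends on one side of an edge. For a half, $\nu(U)=3$.

We claim that $\nu(U)\ge4$ for every other $U$. Take a minimal nonempty finite subtree $S$ such that each branch of $\mathbb T\setminus S$ has either all or none of its ends in $U$.

If $S$ is a vertex, its four branches split two and two, so $\nu(U)=4$. Otherwise $S$ has at least two leaves. By minimality, the three branches at a leaf are not all of the same kind. So each leaf contributes two lines counted by $\nu(U)$, and these lines meet $S$ only at that leaf. This proves the claim.

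The subgroup $W$ is the subgroup generated by all torsion elements of $G_\Gamma$. The $W$-conjugacy classes of involutions correspond bijectively to the lines. So an isomorphism $G_\Gamma\to G_{\Gamma'}$ induces an isomorphism $\theta:J\to J'$ and a $\theta$-equivariant bijection of the set of lines.

Both $J$ and $J'$ act freely and cocompactly on $\mathbb T$, so $\theta$ induces a $\theta$-equivariant homeomorphism of $\partial\mathbb T$. The ends of a line are the fixed points of its stabilizer, so this homeomorphism preserves $\nu$. By the claim, it permutes the halves.

The edges of $\mathbb T$ correspond to the partitions of $\partial\mathbb T$ into two halves, and the vertices correspond to the partitions into four halves. We therefore obtain a $\theta$-equivariant automorphism of $\mathbb T$. It descends to an isomorphism $\Gamma\to\Gamma'$.

Now suppose that $G_\Gamma=A*\langle u\rangle$ with $\langle u\rangle\cong\mathbb Z$. Each nontrivial torsion element lies, together with its centralizer, in a conjugate of $A$. Dividing by $W$ gives $J=\bar A*\langle u\rangle$, with every line stabilizer conjugate into $\bar A$.

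Consider the Cayley tree of $J$ for a basis of $\bar A$ together with $u$. Its boundary is equivariantly identified with $\partial\mathbb T$. No axis of a line stabilizer crosses a $u$-edge. So the ends on one side of a $u$-edge form a set $U$ with $\nu(U)=0$, which is a contradiction. ∎

### 6.2. The metrics

**Lemma 6.** For large $N$, at least half of the $(N!)^2$ pairs of permutations are transitive and satisfy $\sigma(G_\Gamma)\le CN/\log^2N$.

*Proof.* Put $L=\frac1{200}\log N$. Give the petals of the rose length 1. For each $w\in\mathcal W$, take the annulus
$$(\mathbb R/|w|\mathbb Z)\times[0,\log L]\quad\text{with metric}\quad e^{-2y}dx^2+dy^2,$$
and attach it along $y=0$ by the loop $w$. Call the result $D$.

The area of $D$ is at most 6, and its outer circles have total length $6/L$. The vertical retraction of $D$ onto the rose is $L$-Lipschitz.

*Step 1: $D$ has few short loops.* Let $\Omega\subset F\setminus\{1\}$ be the set of elements represented by based loops in $D$ of length at most $3L$. These elements have word length at most $3L^2$. We claim that $|\Omega|\le2e^{72L}$.

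The universal cover of $D$ is $\mathbb T$ with a strip attached along each line. A *jump* of size $j\ge1$ moves a vertex by $j$ edges along a line, and has *cost* $1+\log j$. From each vertex there are 12 jumps of each size.

Lift a based loop of length at most $3L$. An excursion of length $s$ into a strip stays at height at most $s/2$. So its endpoints are at distance at most $se^{s/2}\le e^s$ in $\mathbb T$.

Project the excursions with $s\le1$ to $\mathbb T$, which at most doubles their length. There are at most $3L$ other excursions. After rounding its endpoints to the nearest vertices, each of them can be replaced by at most one jump, of cost at most $1+\log(e^s+1)\le3s$. The remaining paths in $\mathbb T$ have total length at most $9L$, and we replace them by jumps of size 1.

So every element of $\Omega$ is reached by a sequence of jumps of total cost at most $18L$. Since
$$\sum_{j\ge1}12e^{-4(1+\log j)}=12e^{-4}\zeta(4)<\tfrac12,$$
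the sum of $e^{-4\,\mathrm{cost}}$ over all finite sequences of jumps from the base vertex is at most 2. The claim follows.

*Step 2: a random cover.* A random pair of permutations fails to be transitive with probability at most $\sum_{1\le k\le N/2}\binom Nk^{-1}=o(1)$.

A nontrivial reduced word of length $j<N$ fixes a given point with probability at most $j^2/(N-j)$. To see this, follow the word and expose values of the permutations as needed, as in [BrS]. Until a point is repeated, each step exposes a new value. That value is a previously visited point with probability at most $j/(N-j)$.

Call a vertex of $\Gamma$ *bad* if some element of $\Omega$ fixes it. The expected number of bad vertices is $O(N^{0.36}L^4)$. By Markov's inequality, at least half of all pairs are transitive and have at most $\sqrt N$ bad vertices. Fix such a pair, and let $\hat D\supset\Gamma$ be the corresponding cover of $D$.

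*Step 3: lengthening the remaining short loops.* Define a function $\rho$ on $\Gamma$ to be $L^2$ at bad vertices, 1 at the other vertices, and affine on edges. Extend it to $\hat D$ by the vertical retraction, and multiply the length element by $\rho$.

Consider a non-contractible loop whose old length is less than $L$. Each of its points lies over an edge of $\Gamma$, and both endpoints of that edge are within old distance $1+\log L\le L$ of the point. These endpoints are therefore bad, so $\rho=L^2$ along the whole loop. The old length is at least $1/L$, because the retraction to $\Gamma$ is $L$-Lipschitz. So the new length is at least $L$. Since $\rho\ge1$, the new systole is at least $L$.

Each edge of $\Gamma$ lies under three rectangles, and at most $4\sqrt N$ edges meet bad vertices. So for large $N$, the new area is at most $6N+12\sqrt NL^4\le7N$. The outer circles have total new length at most $6N/L+12\sqrt NL\le7N/L$.

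Now divide all lengths by $L$. The systole is at least 1. The area and the total length of the outer circles are each at most $7N/L^2$. Each outer circle is non-contractible, so there are at most $7N/L^2$ of them.

*Step 4: adding the involutions.* The outer circles correspond to the orbits $o$ and represent the elements $w_o$. To each outer circle $\gamma$, attach the flat torus $\gamma\times(\mathbb R/2\mathbb Z)$ along $\gamma\times\{0\}$. This adds a generator $t_o$ commuting with $w_o$.

A loop of length less than 1 either lies in one of these tori or can be pushed into $\hat D$ without increasing its length. In both cases it is contractible.

Finally, cone off each loop $t_o^2$, which has length 4, using Lemma 4. The resulting polyhedron has fundamental group $G_\Gamma$, systole at least 1, and area at most $(1+2+8)\cdot7N/L^2$. ∎

### 6.3. Conclusion

An unlabelled 4-regular graph on $N$ vertices arises from at most $N!\,4^{2N}$ pairs of permutations. Indeed, a pair is specified by numbering the vertices and giving each of the $2N$ edges a letter and a direction.

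By Lemmas 5 and 6, there are therefore at least $N!/(2\cdot16^N)$ pairwise non-isomorphic groups without free factor $\mathbb Z$ and with $\sigma\le CN/\log^2N$. Take $N=\lfloor c_0T\log^2T\rfloor$, where $c_0>0$ is a small absolute constant. For large $T$, all these groups belong to $\mathcal G(T)$, and
$$\log|\mathcal G(T)|\ge N\log N-O(N)\ge cT\log^3T .$$
This proves Theorem E. ∎
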